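\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sd}{\mathbb S^d}
\newcommand{\EV}{\mathbb E}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fx}{\mathfrak X}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rema}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Stable density of group actions]{On stable density of finitely generated groups of diffeomorphisms of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

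\begin{abstract}
We determine the $C^\infty$ closure of the group generated by an arbitrary small perturbation of topological generators of $\SO_{d+1}$, acting on the sphere of dimension $d\ge2$. In the volume preserving case there are three possibilities up to smooth conjugacy: the closure is $\SO_{d+1}$, or the whole identity component of the group of volume preserving diffeomorphisms, or the identity component of the centralizer of the antipodal map in it. Without an invariant volume there are seven. We deduce that the tuples generating a $C^\infty$ dense subgroup of $\Diff_0(\Sd,\Vol)$ form an open set, which is dense near any topological generators of $\SO_{d+1}$. Stable transitivity and stable ergodicity of random rotations are immediate consequences. The main tool holds on any closed manifold: a closed group of diffeomorphisms that nearly contains a compact connected semisimple group contains a smooth conjugate of it.
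\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $M$ is a closed connected manifold of dimension $d\ge 2$, and $\Diff(M)$ is its group of $C^\infty$ diffeomorphisms with the $C^\infty$ topology. We write $\Diff(\Sd,\Vol)$ for the subgroup of $\Diff(\Sd)$ that preserves the round measure. A superscript $\sigma$ indicates the centralizer of the antipodal map $\sigma(x)=-x$. A subscript $0$ indicates the identity component, that is, the set of maps joined to the identity by a smooth isotopy inside the group. We are interested in the group $\langle f_1,\dots,f_m\rangle$ generated by $m\geq 2$ diffeomorphisms.

\begin{defi}
Let $G\subset\Diff(M)$ be a closed subgroup. A tuple $(f_i)_{i=1}^m\in G^m$ \emph{topologically generates} $G$ if $\overline{\langle f_1,\dots,f_m\rangle}=G$. It is \emph{$C^r$-stably dense in $G$} if all tuples in $G^m$ that are close enough to it in the $C^r$ topology topologically generate $G$.
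\end{defi}

A volume preserving tuple is \emph{transitive} if the semigroup it generates has a dense orbit. It is \emph{ergodic} if its invariant Borel sets are null or conull. Dolgopyat and Krikorian \cite{DK} conjectured that stable ergodicity is dense among volume preserving tuples, and Koropecki and Nassiri \cite{KN} conjectured that a generic pair is transitive. The basic test case for these questions is a perturbation of rotations, where there is no hyperbolicity to start from. The following is known.

\begin{thm}[\cite{DK}, \cite{Z}, \cite{DDZ}]\label{thm known}
Let $d\ge2$ and let $R_1,\dots,R_m$ topologically generate $\SO_{d+1}$. For $r$ large, every tuple in $\Diff(\Sd,\Vol)$ that is sufficiently $C^r$ close to $(R_i)_{i=1}^m$ is ergodic, hence transitive.
\end{thm}

For even $d$ this is due to Dolgopyat and Krikorian. For odd $d$, transitivity was proved by Zhang \cite{Z}, and ergodicity recently by DeWitt, Dolgopyat and Zhang \cite{DDZ}. This line of work starts from the dichotomy of \cite{DK}: either the tuple is smoothly conjugate to rotations, or its random products have nonzero Lyapunov exponents. DeWitt \cite{De} extended the dichotomy to isotropic manifolds. Mixing and equidistribution of the perturbed random walks are studied in \cite{DD} and \cite{BZ}.

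These results describe the orbits of points. In this paper we determine the closure of the group itself. It turns out that a volume preserving perturbation which is not conjugate to rotations generates essentially everything.

\begin{thm}\label{thm vol}
Let $d\ge2$, $r_0=100(d+1)$, and let $R_1,\dots,R_m$ topologically generate $\SO_{d+1}$. There is $\delta>0$ with the following property. If $f_i\in\Diff(\Sd,\Vol)$ and $\max_i d_{C^{r_0}}(f_i,R_i)<\delta$, then for some $h\in\Diff(\Sd,\Vol)$ the group $h^{-1}\overline{\langle f_1,\dots,f_m\rangle}h$ is one of
\begin{equation}\label{list 1}
\SO_{d+1},\qquad \Diff^\sigma_0(\Sd,\Vol),\qquad \Diff_0(\Sd,\Vol).
\end{equation}
\end{thm}

There is no genericity assumption here. Unless the $f_i$ commute with a common involution, every volume preserving diffeomorphism in the identity component is a $C^\infty$ limit of words in the $f_i$. The invariant volume can also be dropped.

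\begin{thm}\label{thm seven}
Let $d,r_0,R_1,\dots,R_m$ be as in Theorem \ref{thm vol}. There is $\delta>0$ with the following property. If $f_i\in\Diff(\Sd)$ and $\max_i d_{C^{r_0}}(f_i,R_i)<\delta$, then for some $h\in\Diff(\Sd)$ the group $h^{-1}\overline{\langle f_1,\dots,f_m\rangle}h$ is one of the groups \eqref{list 1} or one of
\begin{equation}\label{list 2}
\SO_0(d+1,1),\qquad \SL_{d+1}(\R),\qquad\Diff^\sigma_0(\Sd),\qquad \Diff_0(\Sd).
\end{equation}
Here $\SO_0(d+1,1)$ acts by M\"obius maps, and $\SL_{d+1}(\R)$ by $x\mapsto Ax/|Ax|$.
\end{thm}

The pairs that topologically generate $\SO_{d+1}$ form an open and dense set \cite{Au}. We obtain an infinite dimensional counterpart of this fact.

\begin{thm}\label{thm open}
Let $d,m\ge2$. Every $m$-tuple that topologically generates $\Diff_0(\Sd,\Vol)$ is $C^{r_0}$-stably dense in this group. Such tuples are $C^\infty$ dense in the neighbourhood of $(R_i)_{i=1}^m$ given by Theorem \ref{thm vol}.
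\end{thm}

The first assertion is global. The second is local, and we make no density claim for tuples far from the rotations. A stably dense pair is stably transitive in a very strong sense: after any small perturbation, it acts minimally on every space on which $\Diff_0(\Sd,\Vol)$ acts continuously and transitively. This includes the spaces of configurations of points and of jets of volume preserving charts. Open sets of actions with strong local properties were constructed by Belliart \cite{Be} and by Fakhari, Nassiri and Rajabzadeh \cite{FNR}. We know of no earlier open set of tuples generating dense subgroups of a full diffeomorphism group in dimension at least two.

Theorem \ref{thm vol} also has consequences for every single perturbation.

\begin{cor}\label{cor k point}
In Theorem \ref{thm vol}, suppose that the $f_i$ are not simultaneously smoothly conjugate to rotations. Then their diagonal action on $(\Sd)^k$ is ergodic for every $k\ge1$, and some element of $\langle f_1,\dots,f_m\rangle$ has positive topological entropy.
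\end{cor}

All these statements rest on the following persistence theorem, which holds on any manifold.

\begin{thm}\label{thm persist}
Let $K$ be a compact connected semisimple Lie group acting smoothly on $M$, and let $R_1,\dots,R_m$ generate a dense subgroup of $K$. If $f_1,\dots,f_m\in\Diff(M)$ are sufficiently $C^{r_0}$ close to $R_1,\dots,R_m$, where $r_0=100(d+1)$, then there is $h\in\Diff(M)$ with
\[
hKh^{-1}\subset\overline{\langle f_1,\dots,f_m\rangle}.
\]
Moreover $h\to\id$ in $C^1$ as $f_i\to R_i$ in $C^{r_0}$. In particular, if $K$ is transitive, then $\langle f_1,\dots,f_m\rangle$ is minimal, and ergodic for the Lebesgue measure class.
\end{thm}

This contains Theorem \ref{thm known}. The proof uses no Lyapunov exponents, no stable manifolds and no Diophantine property of the $R_i$. In the KAM scheme of \cite{DK} one keeps the generators and changes coordinates, and the scheme stops when the error is not close to a coboundary. We also allow the generators to be replaced by other elements of the group. The part of the error that is not a coboundary shows up in the words that would be relations if the maps belonged to $K$. These words lie in the group, so they can be used to cancel the error. The difficulty is that the cancellation requires an average, while in a group one can only form combinations with integer coefficients. We get around this by writing Haar measure minus a Dirac mass as the expectation of a sum of small random dipoles.

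Several ingredients have predecessors. Improving an approximate homomorphism of a compact group by averaging goes back to Grove, Karcher and Ruh \cite{GKR} and to Kazhdan \cite{Ka}. Combining such a step with tame estimates is in the spirit of the linearization and Levi decomposition theorems for Poisson structures \cite{Co,MZ}. The use of words close to the identity to study non-discrete groups of diffeomorphisms goes back to Ghys \cite{Gh}. Fisher and Margulis \cite{FM} proved local rigidity for isometric actions of groups with property (T); there the perturbation satisfies the same relations, whereas here it need satisfy none. For $d=2$, the lists \eqref{list 1} and \eqref{list 2} parallel the list of closed groups of homeomorphisms containing $\SO_3$ studied by Kwakkel and Tal \cite{KT}.

\subsection{Plan of the paper}
Section \ref{sec prelim} collects standard facts on tame estimates, closed subgroups and vector fields on the sphere. Section \ref{sec main} contains the main criterion, Proposition \ref{prop criterion}. In Section \ref{sec class} we classify the closed groups of diffeomorphisms of $\Sd$ that contain the rotations. The theorems are proved in Section \ref{sec proofs}.

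\section{Preliminary}\label{sec prelim}

\subsection{Tame estimates}\label{sub tame}
Let a compact Lie group $K$ act smoothly on $M$. By the Mostow--Palais theorem \cite{Mo}, we may assume that $M$ is an invariant submanifold of an orthogonal representation $\R^n$ of $K$. For $F:M\to\R^n$ we write $\norm{F}_r$ for the $C^r$ norm and $\norm{F}_{L^2}$ for the $L^2$ norm, both defined by the induced metric. The action
\[
(g\cdot F)(x)=gF(g^{-1}x),\qquad g\in K,
\]
preserves these norms. For $u:M\to M$ we set $\hat u=u-\id:M\to\R^n$. Then
\[
\widehat{gug^{-1}}=g\cdot\hat u,\qquad \widehat{uv}=\hat v+\hat u\circ v,\qquad \norm{ug-g}_r=\norm{\hat u}_r .
\]

Constants $C,c$ depend only on $K$ and $M\subset \R^n$, and constants $C_r$ also on $r$. There is $c_0>0$ such that every smooth $u:M\to M$ with $\norm{\hat u}_1\le c_0$ is a diffeomorphism and satisfies, for all $r\ge1$,
\begin{equation}\label{tame}
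\norm{F\circ u}_r\le C_r(\norm{F}_r+\norm{F}_1\norm{\hat u}_r),\qquad
\norm{\widehat{u^{-1}}}_r\le C_r\norm{\hat u}_r .
\end{equation}
If $\pi$ is the nearest point projection onto $M$ and $\norm{Y}_1\le c_0$, then
\begin{equation}\label{proj}
\norm{\pi\circ(\id+Y)-\id}_r\le C_r\norm{Y}_r .
\end{equation}
These are the usual tame estimates; see \cite[Part II]{Ha}. Sobolev embedding and interpolation give
\begin{equation}\label{interp}
\norm{F}_s\le C_r\norm{F}_{L^2}^{1-\theta}\norm{F}_r^{\theta},\qquad \theta=\frac{s+d}{r}\le1 .
\end{equation}

\subsection{The Lie algebra of a closed subgroup}\label{sub lie}
For a closed subgroup $H\subset\Diff(M)$, let $\fh$ be the set of smooth vector fields whose flow lies in $H$. It is closed in the $C^\infty$ topology and invariant under $H$. By Trotter's product formula, which converges in every $C^r$, it is a vector space. Differentiating the action of a flow on $\fh$ shows that $\fh$ is a Lie algebra. The time one map of a smooth time dependent field with values in $\fh$ lies in $H$, since it is a limit of products of flows.

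\subsection{Vector fields on the sphere}\label{sub sphere}
Let $\fx$ be the Lie algebra of smooth vector fields on $\Sd$, let $\fv$ be the subalgebra of divergence free fields, and let $\fk=\mathfrak{so}_{d+1}\subset\fv$. We write $\fx^\sigma$ and $\fv^\sigma$ for the subalgebras fixed by $\sigma_*$. For $k\ge1$ we define:
\begin{itemize}
\item $G_k$, the space of gradients of spherical harmonics of degree $k$;
\item $V_k$, the space of divergence free fields on $\Sd$ whose $d+1$ Euclidean components are spherical harmonics of degree $k$.
\end{itemize}
The map $\sigma_*$ acts by $(-1)^k$ on $G_k$ and by $(-1)^{k+1}$ on $V_k$. We have $V_1=\fk$. The spaces $\fk\oplus G_1$ and $\fk\oplus G_2$ are the Lie algebras of $\SO_0(d+1,1)$ and $\SL_{d+1}(\R)$.

We use the following description; see \cite{IT,Fo}. The spaces $V_k$ and $G_k$ are mutually orthogonal in $L^2$. The $V_k$ span a dense subspace of $\fv$, and together with the $G_k$ they span a dense subspace of $\fx$. Each of them is irreducible under $\mathrm O_{d+1}$. Under $\SO_{d+1}$ they are absolutely irreducible and pairwise non-isomorphic, with two exceptions.
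\begin{itemize}
\item If $d=3$, then $V_k=V_k^+\oplus V_k^-$, where $V_k^\pm$ has spins $(\frac{k\pm1}2,\frac{k\mp1}2)$ under the two simple ideals of $\mathfrak{so}_4$. The $V_k^\pm$ and $G_k$ are pairwise non-isomorphic.
\item If $d=2$, then $V_k\cong G_k$.
\end{itemize}
By the Peter--Weyl theorem, a closed $\SO_{d+1}$-invariant subspace of $\fx$ contains the isotypic components of its elements, and is the closure of their span.

Write $x=(x_0,\dots,x_d)$ and fix a nonzero vector $b$ in the complex span of $e_2,\dots,e_d$. With the bilinear dot product, set
\[
a=e_0+ie_1,\qquad z=a\cdot x,\qquad t=|z|^2,\qquad \beta=b\cdot x,
\]
\[
A=\nabla z=a-zx,\qquad B=zb-\beta a,\qquad A_k=z^{k-1}A,\qquad B_k=z^{k-1}B .
\]
Then $A_k\in G_k\otimes\C$ and $B_k\in V_k\otimes\C$. If $d=3$ we take $b=e_2\pm ie_3$; the two resulting fields $B_k$ are highest weight vectors of the two summands of $V_k$. If $d=2$ we take $b=e_2$; then $A_k$ and $B_k$ span the highest weight space of $G_k\oplus V_k$. As derivations,
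\begin{equation}\label{derivations}
Az=-z^2,\quad A\bar z=2-t,\quad Bz=0,\quad B\bar z=-2\beta,\quad B\beta=(b\cdot b)z,\quad B\bar\beta=|b|^2z .
\end{equation}
Since $B$ is a complex Killing field and $Bz=0$, we have $[A,B]=0$. Hence
\begin{equation}\label{witt}
[A_k,A_l]=(k-l)A_{k+l},\qquad [A_k,B_l]=(1-l)B_{k+l}.
\end{equation}

\section{From approximate to exact compact subgroups}\label{sec main}

In this section $K$ is compact, connected and semisimple, and acts on $M\subset\R^n$ as in Subsection \ref{sub tame}. We fix a bi-invariant metric on $K$ and set $r_0=100(d+1)$. Our criterion is the following.

\begin{prop}\label{prop criterion}
There are $C,\varepsilon_*>0$ with the following property. Let $0<\varepsilon\le\varepsilon_*$ and let $H\subset\Diff(M)$ be a subgroup. Suppose that for every $g\in K$ there is $\gamma\in H$ with $\norm{\gamma-g}_{r_0}<\varepsilon$. Then there is $h\in\Diff(M)$ such that $\norm{\hat h}_1\le C\varepsilon$ and $hKh^{-1}\subset\overline H$.
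\end{prop}

The next two subsections prepare one step of an iteration. The proof is completed in Subsection \ref{sub iteration}.

\subsection{Words to first order}
Consider the group $C^\infty(M,\R^n)\rtimes K$, with product
\[
(X,g)(X',g')=(X+g\cdot X',gg').
\]
A \emph{letter} is a diffeomorphism written in the form $ug$ with $g\in K$, and its \emph{symbol} is $(\hat u,g)$. A word in letters and their inverses has a \emph{value} in $\Diff(M)$. It also has a \emph{symbol}, obtained by evaluating it on the symbols of the letters.

\begin{lemma}\label{lem words}
There is $c>0$ such that the following holds. Consider a word of length $L$ in letters $u_jg_j$ with $\norm{\hat u_j}_1\le\eta$, where $L\eta\le c$. Let $(X,g)$ be its symbol, and write its value as $ug$. Then
\[
\norm{\hat u-X}_0\le C(L\eta)^2,\qquad \norm{\hat u}_r\le C_rL\max_j\norm{\hat u_j}_r\quad(r\ge1).
\]
\end{lemma}

\begin{proof}
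Number the letters by their position, from right to left, and move all elements of $K$ to the right. This gives $u=w_L\cdots w_1$ with $w_j=k_ju_j^{\pm1}k_j^{-1}$ and $k_j\in K$. The same manipulation with symbols gives $X=\sum_j\pm k_j\cdot\hat u_j$. By \eqref{tame} and the identity $\widehat{u_j^{-1}}=-\hat u_j\circ u_j^{-1}$,
\[
\norm{\hat w_j}_r\le C_r\norm{\hat u_j}_r,\qquad \norm{\hat w_j\mp k_j\cdot\hat u_j}_0\le C\eta^2 .
\]
Let $v_j=w_j\cdots w_1$, so that $\hat v_j=\hat v_{j-1}+\hat w_j\circ v_{j-1}$. If $c$ is small, induction and \eqref{tame} give $\norm{\hat v_j}_1\le Cj\eta\le c_0$. Therefore $\norm{\hat w_j\circ v_{j-1}-\hat w_j}_0\le CL\eta^2$. Summing over $j$ gives the first estimate. By \eqref{tame} again,
\[
\norm{\hat v_j}_r\le(1+C_r\eta)\norm{\hat v_{j-1}}_r+C_r\norm{\hat u_j}_r .
\]
Since $(1+C_r\eta)^L\le e^{cC_r}$, the second estimate follows.
\end{proof}

\subsection{Averaging inside a group}

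\begin{defi}
Let $\varepsilon>0$ and let $\Lambda=(\Lambda_r)_{r\ge1}$ be a sequence in $[1,\infty)$. A subgroup $H\subset\Diff(M)$ is \emph{$(\varepsilon,\Lambda)$-close to $K$} if for every $g\in K$ there is $\gamma\in H$ with $\norm{\gamma-g}_1\le\varepsilon$ and $\norm{\gamma-g}_r\le\Lambda_r$ for all $r\ge1$.
\end{defi}

\begin{lemma}\label{lem step}
Let $H$ be $(\varepsilon,\Lambda)$-close to $K$, with $\varepsilon$ smaller than a constant depending only on $K$ and $M$. Then there is $\varphi\in\Diff(M)$ with the following properties.
\begin{enumerate}
\item $\norm{\hat\varphi}_1\le C\varepsilon$, and $\norm{\hat\varphi}_r\le C_r\Lambda_r$ for all $r\ge1$.
\item For every $g\in K$ there is $\gamma'\in\varphi^{-1}H\varphi$ with
\[
\norm{\gamma'-g}_{L^2}\le C\varepsilon^{6/5},\qquad \norm{\gamma'-g}_r\le C_r\varepsilon^{-2/5}\Lambda_r\quad(r\ge1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
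Partition $K$ into finitely many Borel sets of diameter at most $\varepsilon$. On each of them, let $\psi$ be constant, equal to the element of $H$ that the hypothesis attaches to one of its points. Write $\psi(g)=u_gg$ and $X_g=\hat u_g$. We regard $\psi(g)$ as a letter with symbol $(X_g,g)$. Then
\[
\norm{X_g}_1\le C\varepsilon,\qquad\norm{X_g}_r\le C_r\Lambda_r .
\]
With $dk$ the Haar probability measure, set
\[
Y=\int_KX_k\,dk,\qquad \varphi=\pi\circ(\id+Y),\qquad PF=\int_Kk\cdot F\,dk .
\]
Assertion (1) follows from \eqref{proj}. Since $x+X_k(x)\in M$, the component of $X_k(x)$ normal to $M$ is $O(\varepsilon^2)$. The same is then true of $Y(x)$, so
\begin{equation}\label{phi Y}
\norm{\hat\varphi-Y}_0\le C\varepsilon^2 .
\end{equation}
Fix $g\in K$ and let $N=\lceil\varepsilon^{-2/5}\rceil$. We build $\gamma'$ in four steps.

\smallskip
\emph{Step 1: relations.} For $k\in K$, the word $e_k=\psi(gk)\psi(k)^{-1}\psi(g)^{-1}$ has symbol $(Z_k,1)$, where
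\[
Z_k=X_{gk}-X_g-g\cdot X_k .
\]
We have $\norm{Z_k}_1\le C\varepsilon$ and $\int_KZ_k\,dk=Y-g\cdot Y-X_g$. For $p,q\in K$, the word
\[
w(k,p,q)=\psi(p)\,e_k\,\psi(p)^{-1}\,\psi(q)\,e_k^{-1}\,\psi(q)^{-1}
\]
has length $10$ and symbol $(p\cdot Z_k-q\cdot Z_k,1)$.

\smallskip
\emph{Step 2: random dipoles.} Choose a random element $\xi$ of the Lie algebra of $K$ such that $|\xi|\le\operatorname{diam}K$ and $\exp\xi$ is Haar distributed. This is possible because $K$ is connected. Let $j$ be uniform in $\{0,\dots,N-1\}$ and independent of $\xi$. Put
\[
p=\exp(j\xi/N),\qquad q=\exp((j+1)\xi/N).
\]
The sum over $j$ telescopes, so for every $F$
\[
\EV(p\cdot F-q\cdot F)=\tfrac1N(F-PF),\qquad \norm{p\cdot F-q\cdot F}_0\le \tfrac CN\norm{F}_1 .
\]
Let $k$ be Haar distributed and independent of $(p,q)$. Take $N$ independent copies $(k_i,p_i,q_i)$ of $(k,p,q)$, and set $\Sigma=\sum_{i}(p_i\cdot Z_{k_i}-q_i\cdot Z_{k_i})$. Since $P(Y-g\cdot Y)=0$,
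\[
\EV\Sigma=Y-g\cdot Y-X_g+PX_g .
\]
By independence, $\EV\norm{\Sigma-\EV\Sigma}_{L^2}^2\le N(C\varepsilon/N)^2$. We fix an outcome for which $E_g=\Sigma-\EV\Sigma$ satisfies
\begin{equation}\label{error}
\norm{E_g}_{L^2}\le C\varepsilon N^{-1/2}.
\end{equation}
The word $W(g)=w(k_1,p_1,q_1)\cdots w(k_N,p_N,q_N)\,\psi(g)$ has length $10N+1$. Its symbol is $(\Sigma+X_g,g)$, which equals
\begin{equation}\label{symbol W}
(E_g,1)\,(PX_g,1)\,(Y,1)\,(0,g)\,(Y,1)^{-1}.
\end{equation}
We construct such a word $W(g)$ for every $g\in K$.

\smallskip
\emph{Step 3: the invariant part.} By Got\^o's theorem \cite{Go}, every element of a compact connected semisimple Lie group is a commutator. Write $g=[g_1,g_2]$ and consider the word $[W(g_1),W(g_2)]$. The factors $(PX_{g_i},1)$ in \eqref{symbol W} are central, so they cancel in the commutator. Its symbol is therefore
\[
(E+Y-g\cdot Y,\ g),
\]
where $E$ is a sum of four $K$-translates of $\pm E_{g_1},\pm E_{g_2}$.

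\smallskip
\emph{Step 4: conjugation.} Regard $\varphi$ as a letter with symbol $(\hat\varphi,1)$. Let $\gamma'\in\varphi^{-1}H\varphi$ be the value of the word $\varphi^{-1}[W(g_1),W(g_2)]\varphi$. This word has length at most $46N$, and its symbol is $(X',g)$ with
\[
X'=E+(Y-\hat\varphi)-g\cdot(Y-\hat\varphi).
\]
Lemma \ref{lem words} applies because $N\varepsilon$ is small. Together with \eqref{phi Y} and \eqref{error} it gives
\[
\norm{\gamma'-g}_{L^2}\le C(\varepsilon N^{-1/2}+N^2\varepsilon^2)\le C\varepsilon^{6/5},\qquad
\norm{\gamma'-g}_r\le C_rN\Lambda_r . \qedhere
\]
\end{proof}

\subsection{The iteration}\label{sub iteration}

\begin{proof}[Proof of Proposition \ref{prop criterion}]
By compactness of $K$, finitely many elements $\gamma$ suffice in the hypothesis. So $H_0=H$ is $(\varepsilon,\Lambda^{0})$-close to $K$ for some finite sequence $\Lambda^0$ with $\Lambda^0_{r_0}=1$. With $C_r\geq1$ the constants of Lemma \ref{lem step}, define
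\[
\varepsilon_0=\varepsilon,\qquad\varepsilon_{j+1}=\varepsilon_j^{11/10},\qquad \Lambda_r^{j+1}=C_r\varepsilon_j^{-2/5}\Lambda_r^j .
\]
Passing from $j$ to $j+1$ multiplies $\Lambda^j_r\varepsilon_j^5$ by $C_r\varepsilon_j^{1/10}$. This factor is at most $1$ for large $j$. If $r=r_0$ and $\varepsilon_*$ is small, it is at most $1$ for all $j$. Hence
\begin{equation}\label{high}
\Lambda^j_{r_0}\le\varepsilon_j^{-5}\ \text{ for all }j,\qquad \sup_j\Lambda^j_r\varepsilon_j^5<\infty\ \text{ for all }r .
\end{equation}

Suppose that $H_j$ is $(\varepsilon_j,\Lambda^j)$-close to $K$. Let $\varphi_j$ be given by Lemma \ref{lem step}, and set $H_{j+1}=\varphi_j^{-1}H_j\varphi_j$. We apply \eqref{interp} with $s=1$ and $r=r_0$, so that $\theta=1/100$. The elements $\gamma'$ of the lemma then satisfy
\[
\norm{\gamma'-g}_1\le C\big(\varepsilon_j^{6/5}\big)^{99/100}\big(\varepsilon_j^{-11/2}\big)^{1/100}=C\varepsilon_j^{1.133}\le\varepsilon_{j+1},
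\]
provided $\varepsilon_*$ is small. So $H_{j+1}$ is $(\varepsilon_{j+1},\Lambda^{j+1})$-close to $K$, and the construction continues for all $j$.

For $g\in K$, let $\gamma_j\in H_j$ be the corresponding approximation of $g$. Given $s$, apply \eqref{interp} with $r=12(s+d)$ and use \eqref{high}. We get
\begin{equation}\label{all norms}
\norm{\gamma_j-g}_s+\norm{\hat\varphi_j}_s=O(\varepsilon_j^{1/2})\qquad(j\to\infty).
\end{equation}
Let $v_j=\varphi_{j-1}^{-1}\cdots\varphi_0^{-1}$, so that $H_j=v_jHv_j^{-1}$. By \eqref{tame} and induction,
\[
\norm{\hat v_j}_1\le C\sum_{i<j}\varepsilon_i\le C\varepsilon,\qquad
\norm{\hat v_{j+1}-\hat v_j}_s\le C_s\norm{\hat\varphi_j}_s(1+\norm{\hat v_j}_s).
\]
By \eqref{all norms}, the sequence $v_j$ converges in every $C^s$. Its limit $v$ satisfies $\norm{\hat v}_1\le C\varepsilon$, so it is a diffeomorphism. Put $h=v^{-1}$. The elements $v_j^{-1}\gamma_jv_j$ of $H$ converge to $hgh^{-1}$ in the $C^\infty$ topology.
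\end{proof}

\section{Closed groups containing the rotations}\label{sec class}

In this section $K=\SO_{d+1}$ and $M=\Sd$. We use the notation of Subsection \ref{sub sphere}, and write $\langle\cdot,\cdot\rangle$ for the $L^2$ product with respect to the normalized volume. A closed subalgebra of $\fx$ that contains $\fk$ will always be assumed $K$-invariant. This holds for the Lie algebra of any closed group containing $K$.

\begin{prop}\label{prop algebras}
A closed $K$-invariant Lie subalgebra of $\fx$ containing $\fk$ is one of
\[
\fk,\quad \fv^\sigma,\quad\fv,\quad\fk\oplus G_1,\quad\fk\oplus G_2,\quad\fx^\sigma,\quad\fx .
\]
\end{prop}

The first lemma shows that brackets of high frequency fields have a nonzero low frequency component.

\begin{lemma}\label{lem bracket}
The real fields $i[A_k,\bar A_k]$ and $i[B_k,\bar B_k]$ have the following properties.
\begin{enumerate}
\item For $k\ge3$, the field $i[A_k,\bar A_k]$ has a nonzero component in $V_3$.
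\item For $k\ge2$, the field $i[B_k,\bar B_k]$ has nonzero components in $V_1$ and in $V_3$.
\item For $d=3$ and $k\ge3$, the field $i[B_k,\bar B_k]$ has nonzero components in both $V_3^+$ and $V_3^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Theta\in\fk$ be the rotation field of the $(x_0,x_1)$-plane, so that $\Theta z=iz$ and $|\Theta|^2=t$. Put $\rho=(d-1)/2$. The law of $t$ has density proportional to $(1-t)^{\rho-1}$ on $[0,1]$. So the moments $\mu_j=\int t^j$ satisfy
\begin{equation}\label{moments}
\frac{\mu_{j+1}}{\mu_j}=\frac{j+1}{j+1+\rho},\qquad\int t^{j-1}(1-t)=\frac{\rho}{j}\mu_j .
\end{equation}
The field $t\Theta$ is divergence free and its components are odd cubic polynomials, so it lies in $V_1\oplus V_3$. Its $V_1$ component is invariant under $\SO_2\times\mathrm O_{d-1}$, hence is a multiple of $\Theta$. Therefore
\[
T=(t-\tau)\Theta\in V_3,\qquad \tau=\frac{\mu_2}{\mu_1}=\frac{2}{2+\rho}.
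\]

Let $X$ be $A_k$ or $B_k$, and let $W=i[X,\bar X]$. By \eqref{derivations}, $[X,\bar X]z=\chi z$, where
\begin{align*}
\chi&=4(k-1)t^{k-2}-2(k-2)t^{k-1}&&\text{if }X=A_k,\\
\chi&=4(k-1)t^{k-2}|\beta|^2-2|b|^2t^{k-1}&&\text{if }X=B_k .
\end{align*}
So the component of $W$ in the $(x_0,x_1)$-plane is $\chi\Theta$. With $I_j=\int\chi t^j$, we get
\[
\langle W,\Theta\rangle=I_1,\qquad\langle W,T\rangle=I_2-\tau I_1 .
\]

(1) For $k\geq3$ the function $\chi$ is strictly increasing in $t\in[0,1]$. Since $\int(t-\tau)t=0$,
\[
\langle W,T\rangle=\int(\chi(t)-\chi(\tau))(t-\tau)t>0 .
\]

(2) The mean of $|\beta|^2$ given $t$ is $|b|^2(1-t)/(2\rho)$. So \eqref{moments} gives
\[
I_j=-\frac{2|b|^2j\,\mu_{k+j-1}}{k+j-1}.
\]
In particular $I_1\ne0$. Moreover $I_2/I_1=2k/(k+1+\rho)$, which exceeds $\tau$ for $k\ge2$.

(3) Here $\beta=x_2\pm ix_3$, $|\beta|^2=1-t$, $\tau=2/3$, and $t$ is uniform on $[0,1]$. The element of $\SO_4$ that exchanges $z$ and $\beta$ also exchanges $T$ and $T'=(\frac13-t)\Theta'$, where $\Theta'$ is the rotation field with $\Theta'\beta=i\beta$ and $\Theta'z=0$. This element normalizes the maximal torus generated by $\Theta,\Theta'$. So it preserves the zero weight space of each of $V_3^\pm$. These spaces are lines, and their sum contains $T$ and $T'$. Hence they are spanned by $T+T'$ and $T-T'$.

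By \eqref{derivations}, $[B_k,\bar B_k]\beta=-4kt^{k-1}\beta$. Therefore
\[
\langle W,T'\rangle=-4k\int_0^1t^{k-1}(\tfrac13-t)(1-t)\,dt=\frac{8(k-1)}{3(k+1)(k+2)} .
\]
The computation in (2) gives $\langle W,T\rangle=-\frac{16(k-1)}{3k(k+1)(k+2)}$. The ratio of these two numbers is $-k/2$, so $\langle W,T\pm T'\rangle\ne0$ for $k\ge3$.
\end{proof}

\begin{lemma}\label{lem div free}
A closed $K$-invariant subalgebra $\fh$ with $\fk\subset\fh\subset\fv$ is $\fk$, $\fv^\sigma$ or $\fv$.
\end{lemma}

\begin{proof}
The module $\fv$ is multiplicity free. So each irreducible summand is contained in $\fh$ or orthogonal to $\fh$. Suppose $\fh\ne\fk$. Then $\fh\otimes\C$ contains some $B_k$ with $k\ge2$. By Lemma \ref{lem bracket}(2), $\fh$ contains an irreducible summand of $V_3$. If $d=3$, we then apply Lemma \ref{lem bracket}(3) with $k=3$. In all cases $V_3\subset\fh$.

Suppose $V_k\subset\fh$. By \eqref{derivations}, $[t\Theta,B_k]z=2i\beta z^{k+1}$, a nonzero spherical harmonic of degree $k+2$. So the span of $[V_1\oplus V_3,V_k]$ is not orthogonal to $V_{k+2}$. This span is an $\mathrm O_{d+1}$-invariant subspace of $\fh$, so it contains $V_{k+2}$. By induction $\fh$ contains $V_k$ for all odd $k$. Thus $\fv^\sigma\subset\fh$.

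Assume that $\fh$ is neither $\fv^\sigma$ nor $\fv$. Then there are even integers $k,l$ and irreducible summands $U\subset V_k$, $U'\subset V_l$ with $U\subset\fh$ and $U'\perp\fh$. Let $X\in U$, and let $\alpha$ be the $1$-form dual to an element of $U'$. For $Y\in\fv$, integration by parts gives
\[
\int d\alpha(X,Y)=-\int\alpha([X,Y]) .
\]
This vanishes if $\sigma_*Y=Y$, since then $[X,Y]\in\fh$. It vanishes by parity if $\sigma_*Y=-Y$. So $\iota_Xd\alpha$ is orthogonal to $\fv$. It is therefore exact, and $\mathcal L_Xd\alpha=0$.

The fields $Z\in\fv$ such that $\mathcal L_Zd\alpha=0$ for all these $\alpha$ form a closed $K$-invariant subalgebra containing $U$. By Lemma \ref{lem bracket}(2), it contains a nonzero ideal of $\fk$. Since $\alpha\mapsto d\alpha$ is injective on $U'$, this ideal acts trivially on $U'$. This is impossible. For $d\ne3$ the algebra $\fk$ is simple and $U'$ is nontrivial, and for $d=3$ both spins of $U'$ are positive because $l\geq2$.
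\end{proof}

\begin{lemma}\label{lem split}
Let $\fh$ be as in Proposition \ref{prop algebras}. There is a set $S$ of positive integers such that $\fh$ is the closure of $(\fh\cap\fv)\oplus\bigoplus_{k\in S}G_k$.
\end{lemma}

\begin{proof}
For $d\ge3$ this holds because $\fx$ is multiplicity free. Let $d=2$, and let $M_k$ be the intersection of $\fh\otimes\C$ with the span of $A_k,B_k$. We must exclude that, for some $k$, the space $M_k$ is a line spanned by $X=A_k+cB_k$ with $c\ne0$. Suppose that this happens. Then $B_k\notin\fh\otimes\C$, so $k\ge2$ and $\fh\cap\fv\ne\fv$.

We first show that $c^2\ne1$. We have $A\cdot A=-z^2$, $A\cdot B=0$ and $B\cdot B=z^2$. If $c^2=1$, then $X$ is isotropic. So $X$, and the whole $K$-module it generates, take values in one eigenbundle of the complex structure of $\mathbb S^2$. But this module is the complexification of $\fh\cap(G_k\oplus V_k)$, and so contains nonzero real fields. This is a contradiction.

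On $\{z\ne0\}$, put $v=x_2/z$ and write complex vector fields in the frame dual to $dz,dv$. Then
\[
A_k=-z^{k+1}\partial_z,\qquad B_k=z^{k-1}\partial_v,\qquad \bar B=(v^2+z^{-2})\partial_v-2vz\,\partial_z .
\]
It follows that $[\bar B,X]=-2kvX+2cz^k\partial_z-2z^{k-2}\partial_v$, and then that
\begin{equation}\label{second}
\tfrac12[[\bar B,X],X]=(k+1)c\,A_{2k-1}+\big((2k-1)c^2-k+2\big)B_{2k-1}\ \in M_{2k-1}.
\end{equation}

Suppose that $\fh\cap\fv=\fv^\sigma$. Then $B_{2k-1}\in M_{2k-1}$, and \eqref{second} gives $A_{2k-1}\in M_{2k-1}$. By \eqref{witt}, $\fh\otimes\C$ contains $[A_{2k-1},B_3]=-2B_{2k+2}$. This is a contradiction, since $2k+2$ is even.

By Lemma \ref{lem div free}, we are left with the case $\fh\cap\fv=\fk$. Then each nonzero $M_j$ with $j\ge2$ is a line spanned by a field $A_j+c_jB_j$. By \eqref{second},
\[
c_{2k-1}-c_k=\frac{(k-2)(c_k^2-1)}{(k+1)c_k}.
\]
If $k=2$, then $c_3=c_2\neq0$ and we replace $k$ by $3$. So we may assume that $k\ge3$, and then $c_{2k-1}\ne c_k$. Set $s_j=(c_j-c_k)/(c_{2k-1}-c_k)$. If $2\le p<q$ and $M_p,M_q\ne0$, then \eqref{witt} shows that $M_{p+q}\ne0$ and
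\[
s_{p+q}=s_p+\frac{q-1}{q-p}(s_q-s_p).
\]
Start from $s_k=0$, $s_{2k-1}=1$, and use this relation three times with $p=k$. We obtain
\[
s_{3k-1}=2,\qquad s_{4k-1}=\frac{2(3k-2)}{2k-1},\qquad s_{5k-1}=\frac{4(3k-2)}{3k-1}.
\]
The pairs $(p,q)=(2k-1,5k-1)$ and $(3k-1,4k-1)$ now give two expressions for $s_{7k-2}-1$:
\[
\frac{(5k-2)(9k-7)}{3k(3k-1)}\qquad\text{and}\qquad\frac{5k-4}{k}.
\]
Their difference is $\frac{2-2k}{3k(3k-1)}\ne0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop algebras}]
Let $S$ be given by Lemma \ref{lem split}. If $S=\emptyset$ we apply Lemma \ref{lem div free}. So let $S\neq\emptyset$.

Suppose that $\fh\cap\fv=\fk$. Then $S\subset\{1,2\}$ by Lemma \ref{lem bracket}(1), and $S\ne\{1,2\}$ by \eqref{witt}. So $\fh$ is $\fk\oplus G_1$ or $\fk\oplus G_2$.

Otherwise $\fv^\sigma\subset\fh$. We claim that $S$ is a union of residue classes modulo $2$. Suppose that $k\in S$ and $l\notin S$ are positive integers of the same parity. Let $\phi,\phi'$ be spherical harmonics of degrees $k,l$, and write $\phi=\dv X$ with $X\in G_k$. For $Y\in\fv$ we have $Y\phi=\dv[Y,X]$. Thus $\int\phi'\,Y\phi=0$ when $\sigma_*Y=Y$, because $\phi'$ is orthogonal to $\dv\fh$. The same holds by parity when $\sigma_*Y=-Y$. So $\phi'd\phi$ is exact, and $d\phi'\wedge d\phi=0$ for all such $\phi,\phi'$. This is absurd. At each point, the differentials of the harmonics of a given positive degree span a nonzero $\SO_d$-invariant subspace of the cotangent space, hence all of it. The claim follows.

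If $S$ contains the odd integers, then $\fh\otimes\C$ contains $[A_1,A_3]=-2A_4$ and $[A_1,B_3]=-2B_4$. By the claim and Lemma \ref{lem div free}, $\fh=\fx$.

It remains to treat the case where $S$ is the set of even integers. Then all functions in $\dv\fh$ are even. Take $0\ne X\in G_2$ and $Y\in V_2$ such that $Y(\dv X)\not\equiv0$. The function $\dv[Y,X]=Y(\dv X)$ is odd, so $Y\notin\fh$. Hence $\fh\cap\fv=\fv^\sigma$ and $\fh=\fx^\sigma$.
\end{proof}

\begin{prop}\label{prop groups}
There is $\delta_0>0$, depending only on $d$, with the following property. Every closed subgroup $H\subset\Diff(\Sd)$ containing $K$ contains a group $G$ from \eqref{list 1} or \eqref{list 2} such that:
\begin{enumerate}
\item $G$ is closed, and contains every $u\in H$ with $\norm{\hat u}_1<\delta_0$;
\item if $G$ commutes with $\sigma$, then so does $H$.
\end{enumerate}
\end{prop}

\begin{proof}
The Lie algebra $\fh$ of $H$ is one of the seven in Proposition \ref{prop algebras}. Let $G$ be the corresponding group. By Subsection \ref{sub lie}, $G\subset H$ and $u_*\fh=\fh$ for all $u\in H$. Note that the only diffeomorphisms commuting with $K$ are $\id$ and $\sigma$, because the stabilizer of a point $x$ fixes only $\pm x$.

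Let $u\in H$. If $\fh\subset\fx^\sigma$, then $u\sigma u^{-1}$ fixes each field of $u_*\fh\supset\fk$, so it equals $\sigma$. This proves (2). Similarly, if $\fh\subset\fv$, then $u_*\Vol$ is $K$-invariant, so $u$ preserves $\Vol$.

Now let $\norm{\hat u}_1$ be small. Suppose first that $\fh$ is finite dimensional. Then $G$ is closed, $\fh$ is semisimple, and $u_*$ is an automorphism of $\fh$ close to the identity. So $u_*=g_*$ on $\fh$ for some $g\in G$ close to the identity. The map $g^{-1}u$ commutes with $K$ and is not $\sigma$. Hence $u=g$.

In the four remaining cases, $G$ is the identity component of a closed group $G'$, defined by preserving $\Vol$, or $\sigma$, or both, or neither. We have seen that $H\subset G'$. For $u\in G'$ with $\norm{\hat u}_1$ small, the maps $u_s=\pi\circ(\id+s\hat u)$ form an isotopy from $\id$ to $u$. They commute with $\sigma$ if $u$ does. If $G'$ preserves volume, we apply Moser's argument \cite{Mos} to the densities $u_s^*\Vol$, solving the divergence equation with the Green operator of the round metric. This yields a smooth family $v_s$ such that $u_sv_s$ preserves $\Vol$ and $v_0=v_1=\id$. Moreover $v_s$ commutes with $\sigma$ whenever $u_s$ does. In all four cases $u\in G$. In particular $G$ is an open subgroup of $G'$, and so it is closed.
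\end{proof}

\section{Proof of the main theorems}\label{sec proofs}

We write $\Gamma_f=\langle f_1,\dots,f_m\rangle$ for a tuple $f=(f_i)_{i=1}^m$.

\begin{proof}[Proof of Theorem \ref{thm persist}]
Let $0<\varepsilon\le\varepsilon_*$. Choose finitely many words whose values at $(R_i)$ form an $\varepsilon/2$-net of $K$ for the $C^{r_0}$ distance. Word maps are continuous in the $C^{r_0}$ topology. So $\Gamma_f$ satisfies the hypothesis of Proposition \ref{prop criterion} when $f$ is close enough to $(R_i)$. This gives $h$ with $\norm{\hat h}_1\le C\varepsilon$.

A closed $\Gamma_f$-invariant set is invariant under $\overline{\Gamma_f}$. The same holds modulo null sets for a measurable invariant set $E$, because $1_E\circ\gamma$ depends continuously in $L^1$ on $\gamma\in\Diff(M)$. If $K$ is transitive, then so is $hKh^{-1}$, and minimality and ergodicity follow.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm seven} and \ref{thm vol}]
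By Theorem \ref{thm persist}, the closed group $H=h^{-1}\overline{\Gamma_f}h$ contains $K=\SO_{d+1}$. Let $G\subset H$ be given by Proposition \ref{prop groups}. If $\delta$ is small, the elements $R_i^{-1}h^{-1}f_ih$ of $H$ are $\delta_0$-close to the identity in $C^1$. So they lie in $G$, and hence $h^{-1}f_ih\in G$. Since $G$ is closed, $H=G$. This proves Theorem \ref{thm seven}.

If the $f_i$ preserve $\Vol$, then $G$ preserves $h^*\Vol$. As $K\subset G$, we get $h^*\Vol=\Vol$. So $h$ and $G$ preserve volume, and $G$ is in the list \eqref{list 1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor k point}]
After conjugation, $\overline{\Gamma_f}\supset\Diff_0^\sigma(\Sd,\Vol)$. An invariant $L^2$ function on $(\Sd)^k$ is invariant under $\overline{\Gamma_f}$. As a distribution, it is therefore annihilated by the diagonal action of $\fv^\sigma$. These fields span the tangent space at every point of the set $\{x_i\ne\pm x_j\text{ for }i\ne j\}$, which is open, connected and conull. So the function is constant.

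The group $\Diff_0^\sigma(\Sd,\Vol)$ contains a map with a horseshoe, supported in two antipodal balls. The elements of $\Gamma_f$ that are $C^1$ close to it have positive topological entropy.
\end{proof}

For Theorem \ref{thm open}, let $\mathcal G=\Diff_0(\Sd,\Vol)$ and let $\mathcal D\subset\mathcal G^m$ be the set of tuples that topologically generate $\mathcal G$.

\begin{lemma}\label{lem involution}
Let $f\in\mathcal G^m$ satisfy $\SO_{d+1}\subset\overline{\Gamma_f}$, and let $\eta>0$. Every $f'\in\mathcal G^m\setminus\mathcal D$ that is sufficiently $C^{r_0}$ close to $f$ commutes with a smooth involution $\iota$ such that $\norm{\iota-\sigma}_0<\eta$.
\end{lemma}

\begin{proof}
As in the proof of Theorem \ref{thm persist}, Proposition \ref{prop criterion} applies to $\Gamma_{f'}$ with $\varepsilon$ as small as we wish. So $H=h^{-1}\overline{\Gamma_{f'}}h$ contains $\SO_{d+1}$ for some $h$ close to the identity. As above, $h$ and $H$ preserve $\Vol$. The group $G$ of Proposition \ref{prop groups} is not $\mathcal G$, since $f'\notin\mathcal D$. So $G$ commutes with $\sigma$, and hence so does $H$. Take $\iota=h\sigma h^{-1}$.
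\end{proof}

\begin{proof}[Proof of Theorem \ref{thm open}]
Let $f\in\mathcal D$. Some word in $f$ does not commute with $\sigma$. For $f'$ close to $f$, the same word in $f'$ commutes with no map that is $C^0$ close to $\sigma$. By Lemma \ref{lem involution}, $f'\in\mathcal D$. This proves the first assertion.

Suppose now that the neighbourhood in Theorem \ref{thm vol} contains a nonempty $C^\infty$ open set $\mathcal O$ disjoint from $\mathcal D$. Take $f\in\mathcal O$. After conjugating $f$ and $\mathcal O$, we may assume that $\overline{\Gamma_f}$ is $\SO_{d+1}$ or $\Diff^\sigma_0(\Sd,\Vol)$.

We may also assume that some word of odd length in $f$ has a fixed point. In the first case, we perturb $f_1$ to a rotation of odd order; the tuple still topologically generates $\SO_{d+1}$, by Theorem \ref{thm persist}. In the second case, the words of even length form a subgroup of index at most two in $\Gamma_f$. This subgroup is dense in the connected group $\overline{\Gamma_f}$. So the words of odd length are dense too, and one of them is close to a map with a nondegenerate fixed point.

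Consider the graph with vertex set $\Sd$ and with an edge $(y,i)$ from $y$ to $f_i(y)$ for all $y$ and $i$. The map $\sigma$ acts on this graph without fixed vertices. A shortest closed path of odd length is a simple cycle $\mathcal C$. Its vertex set has odd cardinality, so it is not $\sigma$-invariant. Hence $\mathcal C$ has an edge $e=(y,i)$ that is not in $\sigma\mathcal C$. Let $x$ be a vertex of $\mathcal C$, and let $w$ be the word read along $\mathcal C$ from $x$. Then $w(f)$ fixes $x$ and $\sigma x$.

By a perturbation at $e$ we mean replacing $f_i$ by $f_i\circ\phi$, where $\phi\in\mathcal G$ is $C^\infty$ close to the identity, fixes $y$, and is supported in a small ball containing no other vertex of $\mathcal C\cup\sigma\mathcal C$. This keeps both cycles and does not change the derivative of $w(f)$ at $\sigma x$. The cycle $\mathcal C$ passes through $e$ exactly once. So the derivative at $x$ can be multiplied in this way by any matrix of determinant one close to the identity.

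First we perturb at $e$ and at $\sigma e$ symmetrically, so that $1$ is not an eigenvalue at $x$ or at $\sigma x$. The new tuple, still called $f$, lies in $\mathcal O$ and commutes with $\sigma$. By Proposition \ref{prop criterion}, $\overline{\Gamma_f}$ contains $h\SO_{d+1}h^{-1}$ for some volume preserving $h$. Then $h^{-1}\sigma h$ commutes with $\SO_{d+1}$, so $h$ commutes with $\sigma$. After conjugating by $h$, we may assume that $\SO_{d+1}\subset\overline{\Gamma_f}$.

Next we perturb at $e$ only. We get $f'\in\mathcal O$, arbitrarily close to $f$, such that the derivatives of $w(f')$ at $x$ and at $\sigma x$ have different traces. By Lemma \ref{lem involution}, $f'$ commutes with a smooth involution $\iota$ arbitrarily close to $\sigma$. Then $\iota x$ is a fixed point of $w(f')$ close to $\sigma x$. Since $\sigma x$ is a nondegenerate fixed point of $w(f)$, we must have $\iota x=\sigma x$. So $D\iota(x)$ conjugates the two derivatives, a contradiction.
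\end{proof}

\begin{rema}
Theorem \ref{thm seven} also recovers the linearization theorem of \cite{DK}. Suppose that all Lyapunov exponents of some stationary measure vanish. The invariance principle \cite{AV} then gives a probability measure on the projectivized tangent bundle that is invariant under all the $f_i$, hence under $\overline{\Gamma_f}$. The rotations act transitively on this bundle, so after conjugation the measure is the Liouville measure. Among the seven groups, only $\SO_{d+1}$ preserves it.
\end{rema}

\begin{thebibliography}{DDZ}

\bibitem[Au]{Au} H. Auerbach, \emph{Sur les groupes lin\'eaires born\'es (III)}, Studia Math. 5 (1934).

\bibitem[AV]{AV} A. Avila, M. Viana, \emph{Extremal Lyapunov exponents: an invariance principle and applications}, Invent. Math. 181 (2010).

\bibitem[Be]{Be} M. Belliart, \emph{On the dynamics of certain actions of free groups on closed real analytic manifolds}, Comment. Math. Helv. 77 (2002).

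\bibitem[BZ]{BZ} T. B\'enard, Z. Zhang, \emph{Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime}, arXiv:2605.27008.

\bibitem[Co]{Co} J. Conn, \emph{Normal forms for smooth Poisson structures}, Ann. of Math. 121 (1985).

\bibitem[De]{De} J. DeWitt, \emph{Simultaneous linearization of diffeomorphisms of isotropic manifolds}, J. Eur. Math. Soc. 26 (2024).

\bibitem[DD]{DD} J. DeWitt, D. Dolgopyat, \emph{Conservative coexpanding on average diffeomorphisms}, arXiv:2503.06855.

\bibitem[DDZ]{DDZ} J. DeWitt, D. Dolgopyat, Z. Zhang, \emph{Ergodicity of (co)expanding on average random dynamical systems}, arXiv:2605.21199.

\bibitem[DK]{DK} D. Dolgopyat, R. Krikorian, \emph{On simultaneous linearization of diffeomorphisms of the sphere}, Duke Math. J. 136 (2007).

\bibitem[FNR]{FNR} A. Fakhari, M. Nassiri, H. Rajabzadeh, \emph{Stable local dynamics: expansion, quasi-conformality and ergodicity}, arXiv:2102.09259.

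\bibitem[FM]{FM} D. Fisher, G. Margulis, \emph{Almost isometric actions, property (T), and local rigidity}, Invent. Math. 162 (2005).

\bibitem[Fo]{Fo} G. B. Folland, \emph{Harmonic analysis of the de Rham complex on the sphere}, J. Reine Angew. Math. 398 (1989).

\bibitem[Gh]{Gh} \'E. Ghys, \emph{Sur les groupes engendr\'es par des diff\'eomorphismes proches de l'identit\'e}, Bol. Soc. Brasil. Mat. 24 (1993).

\bibitem[Go]{Go} M. Got\^o, \emph{A theorem on compact semi-simple groups}, J. Math. Soc. Japan 1 (1949).

\bibitem[GKR]{GKR} K. Grove, H. Karcher, E. Ruh, \emph{Group actions and curvature}, Invent. Math. 23 (1974).

\bibitem[Ha]{Ha} R. Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. 7 (1982).

\bibitem[IT]{IT} A. Ikeda, Y. Taniguchi, \emph{Spectra and eigenforms of the Laplacian on $S^n$ and $P^n(\mathbb C)$}, Osaka J. Math. 15 (1978).

\bibitem[Ka]{Ka} D. Kazhdan, \emph{On $\varepsilon$-representations}, Israel J. Math. 43 (1982).

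\bibitem[KN]{KN} A. Koropecki, M. Nassiri, \emph{Transitivity of generic semigroups of area-preserving surface diffeomorphisms}, Math. Z. 266 (2010).

\bibitem[KT]{KT} F. Kwakkel, F. Tal, \emph{Homogeneous transformation groups of the sphere}, arXiv preprint (2013).

\bibitem[MZ]{MZ} P. Monnier, N. T. Zung, \emph{Levi decomposition for smooth Poisson structures}, J. Differential Geom. 68 (2004).

\bibitem[Mos]{Mos} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965).

\bibitem[Mo]{Mo} G. D. Mostow, \emph{Equivariant embeddings in Euclidean space}, Ann. of Math. 65 (1957).

\bibitem[Z]{Z} Z. Zhang, \emph{On stable transitivity of finitely generated groups of volume preserving diffeomorphisms}, Ergodic Theory Dynam. Systems 39 (2019); arXiv:1701.05272.

\end{thebibliography}

\end{document}
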